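\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}

\title{On the Recourse of Load Balancing with Arrivals and Departures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Dynamic load balancing} asks to keep unit jobs assigned to $n$ servers while jobs arrive and depart, where each job may run only on its own subset of the servers. Since the work of Westbrook in the 1990s, it has been known that $O(\log n)$ reassignments per update suffice to stay within a constant factor of the optimal maximum load. We show that a logarithmic number is not necessary.

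We give three online algorithms, each with amortized recourse $O((\log\log n)^2\log\log\log n)$:
(1) a randomized algorithm whose load is always within a constant factor of the current optimum,
(2) a deterministic algorithm whose load is within a factor $O(\log\log n)$, and
(3) a deterministic algorithm with a constant factor when jobs may be split.
The algorithms make their own prediction, namely that no job will depart during the current block of time. They confine the repair of a wrong prediction to a set of servers whose size is governed by the number of errors.

The logarithmic bound was recently broken for edge orientation, which is the special case of two servers per job. Our results allow arbitrary sets of servers.
\end{abstract}

\tableofcontents

\section{Introduction}

Many online problems become much easier when a few earlier decisions may be revised. The number of revisions is called the \emph{recourse}. One of the oldest problems studied in this way is load balancing with restricted assignment. Jobs arrive and depart, each job names the servers that can run it, and the largest number of jobs on a server should stay close to the optimum. The same problem describes a dynamic bipartite matching with enlarged capacities, or a low out-degree orientation of a dynamic hypergraph.

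Without recourse, the best competitive ratio on $n$ servers is $\Theta(\sqrt n)$ \cite{ABK94,AKPPW97}. Phillips and Westbrook \cite{PW98} obtained ratio $O(\log n)$ with constant amortized recourse. A constant ratio with recourse $O(\log n)$ was obtained by Awerbuch, Azar, Plotkin and Waarts \cite{AAPW01} when the optimal load is at least logarithmic, and by Westbrook \cite{Wes00} in general. If jobs never depart, ratio and recourse can both be constant, as shown by Gupta, Kumar and Stein \cite{GKS14}. Later work extended the arrival-only setting to other norms and to unrelated machines \cite{BKPPS17,KLS23}. With departures, Westbrook's bound has, to our knowledge, not been improved.

To see where the logarithm comes from, suppose that the optimal load is $1$ and that we allow load $2$. The jobs on $s$ full servers can together use at least $2s$ servers. A new job can therefore always be accommodated by a chain of $O(\log n)$ moves. Without departures, full servers stay full and long chains are rare. A departure destroys this monotonicity, and it is conceivable that a long chain can be forced again and again. This leads to the question that we answer here:
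\begin{center}
\emph{Do departures make logarithmic recourse necessary for a constant competitive ratio?}
\end{center}

\subsection{Contribution and Paper Outline}

The answer is no. Table~\ref{tbl:results} compares our bounds with earlier ones.

\begin{theorem}[Informal, cf.\ Theorem~\ref{thm:main}]
There is a randomized online algorithm that is $O(1)$-competitive against the current optimal load and has expected amortized recourse $O((\log\log n)^2\log\log\log n)$. The same recourse is achieved deterministically with ratio $O(\log\log n)$, and with ratio $O(1)$ if jobs may be split.
\end{theorem}

\begin{table}[tb]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Setting & Ratio & Amortized Recourse & Reference\\
\hline
No departures & $O(1)$ & $O(1)$ & \cite{GKS14}\\
General & $\Theta(\sqrt n)$ & $0$ & \cite{ABK94,AKPPW97}\\
General & $O(\log n)$ & $O(1)$ & \cite{PW98}\\
General & $O(1)$ & $O(\log n)$ & \cite{Wes00}\\
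\hline
General, randomized & $O(1)$ & $(\log\log n)^{2+o(1)}$ & Thm.~\ref{thm:main}\\
General, deterministic & $O(\log\log n)$ & $(\log\log n)^{2+o(1)}$ & Thm.~\ref{thm:main}\\
Split jobs, deterministic & $O(1)$ & $(\log\log n)^{2+o(1)}$ & Thm.~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Load balancing of unit jobs on $n$ servers. Some of the earlier ratios are measured against the peak of the optimal load. Ours are measured against its current value.}
\label{tbl:results}
\end{table}

\paragraph*{Filters: Paying for Wrong Predictions Only}
Our approach has parallels with the work of Henzinger, Saha, Seybold and Ye \cite{HSSY23} on dynamic algorithms with predictions. Their algorithms solve the predicted instance, separate the \emph{permanent} part of a time window from its \emph{active} part, and correct only the active part, whose size is bounded by the prediction error. Their lower bounds use the fact that an algorithm can produce a prediction for itself. These two ideas have analogues here, in a problem where no prediction is supplied.

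We cut time into blocks and predict that no job departs during a block. This prediction does harm only for \emph{short} jobs, which both arrive and depart inside the block. In Section~\ref{sec:filter}, we describe a \emph{filter}, an arrival-only data structure that ignores all departures. It can get stuck only on a set of active servers, and the size of this set is bounded essentially by the number of short jobs. The filter uses distance labels as in push-relabel algorithms \cite{GT88}. The geometric decay of such labels under spare capacity also underlies the arrival-only bounds of \cite{GKS14}.

\paragraph*{Recursion on Time: Either Short or Long}
In Section~\ref{sec:recursion}, we split $T$ rounds into $\sqrt T$ blocks, in the manner of van Emde Boas \cite{vEB77}. Jobs that survive their block go to one recursive instance, which acts once per block. Jobs that are trapped on active servers go to another, which lives for one block. Recursion over time windows is a standard tool for offline dynamic problems \cite{Epp94}. Online, we do not know which of the two instances a job belongs to, and sending it to both would cost $2^{\log\log n}=\log n$. The filter makes this decision for us, up to an error that is additive at each level.

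\paragraph*{Sharing Servers: From Doubly Logarithmic to Constant Load}
In Section~\ref{sec:algorithms}, we first give a warm-up in which every level of the recursion has its own capacity. It loses a factor $O(\log\log n)$ in the load. To remove this factor, we hand a server over from the filter to the recursion gradually, by averaging over several label thresholds. Each level then costs only a factor $1+O(1/\log\log n)$, but the jobs become split.

\paragraph*{Rounding and Unknown Load}
In Section~\ref{sec:rounding}, we turn split assignments into ordinary ones with a constant loss in both load and recourse. The proof adapts Moser's analysis of resampling \cite{Mos09,MT10}. In Section~\ref{sec:agnostic}, we remove the assumption that the optimal load is known, using layers of geometrically increasing capacity in the spirit of \cite{Wes00}.

We treat unit jobs only, whereas some of the earlier algorithms also allow job sizes. The randomized bound is for an oblivious adversary. We prove no lower bound, so the exact recourse remains open.

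\paragraph*{Recent Work}
If every job has two servers, the problem is dynamic edge orientation, for which Brodal and Fagerberg \cite{BF99} proved recourse $O(\log n)$. Hiken and Wein \cite{HW26} recently obtained $O(\alpha\log\log n)$ for arboricity $\alpha$. This was improved to $O(\log\log n)$ in \cite{LogLog26}, and an iterated logarithmic bound is announced in \cite{Iter26}. For two servers per job, these bounds are better than ours.

The results of \cite{HW26,LogLog26} apply to the algorithm of \cite{BF99}, which is competitive with every offline strategy because an edge that leaves the wrong endpoint arrives at the right one. This argument is not available with more servers per job. The method of Bhattacharya, Buchbinder, Levin and Saranurak \cite{BBLS23} competes with offline strategies in general, but it loses a factor logarithmic in the number of servers per job. Our algorithms make no comparison with an offline strategy.

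\section{Preliminaries and Batched Calls}
\label{sec:prelims}

\begin{definition}[Dynamic Load Balancing]
There is a set $V$ of $n$ servers and initially no job. Each {\bf update} is the arrival of a new job $j$ with a nonempty set $S_j\subseteq V$, or the departure of a job. Time $t$ is the moment after the $t$-th update. The times at which a job is present, or {\bf alive}, form an interval, its {\bf lifetime}.

At every time, the algorithm must assign each alive job $j$ to a server in $S_j$, without knowing later updates. The {\bf load} is the largest number of jobs on a server, and $\OPT_t$ is the least possible load at time $t$. The {\bf cost} is the total number of assignments and reassignments.
\end{definition}

A job $j$ is \emph{confined} to $Y\subseteq V$ if $S_j\subseteq Y$. A set of jobs is \emph{$\alpha$-feasible} if it can be assigned with load at most $\alpha$. By Hall's theorem, this holds if and only if, for every $Y$, at most $\alpha|Y|$ of its jobs are confined to $Y$.

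\begin{definition}[Split Assignments]
In a {\bf $K$-split assignment}, each job $j$ consists of $K$ numbered {\bf pieces}, and each piece is placed on a server in $S_j$. A piece contributes $1/K$ to the load of its server. Placing a new piece, or moving a piece, costs $1/K$.
\end{definition}

Ordinary assignments are the case $K=1$. Until Section~\ref{sec:agnostic}, we assume that an integer $\alpha\ge1$ is known with $\OPT_t\le\alpha$ for all $t$. Logarithms are binary, and $n\ge2$. We fix
\[
\lambda=\max\{2,\lceil\log\log n\rceil\},\qquad h=\lceil\log(4\lambda^2)\rceil,\qquad T_i=2^{2^i}.
\]
Thus $T_{i+1}=T_i^2$ and $T_\lambda\ge n$. Our target recourse is $O(\lambda^2h)$. We count only reassignments, although all algorithms below run in polynomial time.

\begin{definition}[Calls]
A {\bf call} $C$ of rank $i$ acts at $T_i$ given times, its {\bf rounds}. In each round it is {\bf handed} some jobs that are alive at that time and were not handed to it before. It then outputs a $K_i$-split assignment of all alive jobs handed to it so far. The number $K_i$ depends only on the rank.

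We write $u(C)$ for the number of jobs handed to $C$. We write $\cost(C)$ for the number of pieces that are new or have moved since the previous round, summed over all rounds and divided by $K_i$.
\end{definition}

It suffices to implement calls of rank $\lambda$.

\begin{lemma}\label{lem:top}
Suppose that calls of rank $\lambda$ have load at most $B$ and satisfy $\cost(C)\le c\cdot u(C)$. Then there is an online algorithm that maintains a $K_\lambda$-split assignment with load at most $B+\alpha$ and cost at most $(2c+1)m$ on $m$ updates.
\end{lemma}

\begin{proof}
Hold a round at the times $0,\alpha,2\alpha,\dots$, and start a new call after every $T_\lambda$ rounds. In each round, hand to the current call all alive jobs that it does not have yet, and adopt its output. A job that arrives between two rounds waits on an arbitrary allowed server. At most $\alpha$ jobs wait at once, and placing them costs at most $m$ in total.

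A job is handed over in the first round after its arrival, and again whenever a new call starts. At most $\alpha n$ jobs are alive at any time, and the starts are $\alpha T_\lambda\ge\alpha n$ updates apart. Hence at most $2m$ jobs are handed over in total. If the updates end during a call, we complete that call for the analysis with steps in which nothing changes.
\end{proof}

\section{Filters: Load Balancing without Departures}
\label{sec:filter}

A \emph{filter} has a capacity $Q$, a maximum label $R\ge h$, and a number $K$ of pieces per job. It is never told about departures, so departed jobs stay in it. We maintain the following data.
\begin{enumerate}
\item A placement of pieces on allowed servers, with at most $Q$ pieces per server. A server with exactly $Q$ pieces is {\bf full}.
\item A {\bf label} $\ell(v)\in\{0,\dots,R\}$ for each server. The label of a job is $\ell(j)=\min_{v\in S_j}\ell(v)$.
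\end{enumerate}
A filter starts from a placement in which no server is full, with all labels $0$. To insert a job, we run Algorithm~\ref{alg:insert} on each of its pieces.

\begin{algorithm}[ht]
\caption{$\mathbf{Insert}(\pi)$, for a piece $\pi$ of job $j$}
\label{alg:insert}
\begin{algorithmic}[1]
\If{$\ell(j)=R$} leave $\pi$ unplaced and \Return \EndIf
\Loop
  \State Let $j'$ be the job of $\pi$, and choose $v\in S_{j'}$ with $\ell(v)=\ell(j')$
  \If{$\ell(v)=0$} place $\pi$ on $v$ and exit the loop \EndIf
  \State Choose a piece $\pi'$ on $v$ whose job has label $\ell(v)-1$
  \State Replace $\pi'$ by $\pi$ on $v$, and set $\pi\gets\pi'$
\EndLoop
\While{some full $v$ with $\ell(v)<R$ holds only pieces of jobs with label at least $\ell(v)$}
  \State $\ell(v)\gets\ell(v)+1$
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:filter}
Algorithm~\ref{alg:insert} is well defined. Neither the label of a server nor its number of pieces ever decreases. Between insertions, the following hold.
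\begin{enumerate}
\item[(F1)] Every server with a positive label is full.
\item[(F2)] If a piece of $j$ is on $v$, then $\ell(j)\ge\ell(v)-1$.
\item[(F3)] Every full server $v$ with $\ell(v)<R$ holds a piece of a job with label $\ell(v)-1$.
\item[(F4)] All pieces of a job with label less than $R$ are placed.
\end{enumerate}
Inserting a piece of $j$ makes $\ell(j)+1$ placements if $\ell(j)<R$, and none otherwise.
\end{lemma}

\begin{proof}
The properties hold initially. Suppose that they hold before an insertion with $\ell(j)<R$. The loop visits servers with labels $\ell(j),\ell(j)-1,\dots,0$, so it visits none twice. At a positive label, (F1) and (F3) provide the piece $\pi'$. By (F3), a server with label $0$ is not full, so the last placement respects the capacity.

Every piece is placed on a server whose label equals that of its job, which preserves (F2). The final loop raises only full servers, which preserves (F1). It raises a server only if (F2) stays true there, and raising labels cannot violate (F2) elsewhere. When it stops, (F3) follows from (F2) and the stopping condition. A piece stays unplaced only if its job has label $R$, which gives (F4).
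\end{proof}

Let $Z_r=\{v:\ell(v)\ge r\}$. A job has label at least $r$ exactly when it is confined to $Z_r$. We call the servers in $Z_h$, and the jobs confined to them, \emph{active}. The next lemma bounds the active part by the error of the prediction that the jobs in the filter are nearly feasible together.

\begin{lemma}[Few Active Servers]\label{lem:active}
Suppose that $Q\ge4\alpha K$, and that the jobs in the filter consist of two $\alpha$-feasible sets and $d$ further jobs. Then
\[
\alpha|Z_h|\le\frac{\alpha|Z_1|}{2\lambda^2}+\frac d2,
\]
and at most $2\alpha|Z_h|+d$ jobs are active.
\end{lemma}

\begin{proof}
At most $2\alpha|Y|+d$ of the jobs are confined to any set $Y$. This gives the second claim. For $1\le r<h$, the servers in $Z_{r+1}$ are full by (F1), and their pieces belong to jobs confined to $Z_r$ by (F2). Therefore
\[
4\alpha K|Z_{r+1}|\le K(2\alpha|Z_r|+d),\qquad\text{that is,}\qquad \alpha|Z_{r+1}|\le\frac{\alpha|Z_r|}{2}+\frac d4 .
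\]
Iterating gives $\alpha|Z_h|\le2^{1-h}\alpha|Z_1|+d/2$, and $2^{1-h}\le1/(2\lambda^2)$.
\end{proof}

\section{Recursion on Time: A Framework for Low Recourse}
\label{sec:recursion}

Both of our constructions follow one template. It has an integer parameter $G\ge1$, and $K_{i+1}=GK_i$.

\subsection{The Template}

A call of rank $0$ has two rounds. The jobs handed in one round are all alive at that time, so they are $\alpha$-feasible. We assign them with load at most $\alpha$, keep the pieces of each job together, and never move them. The load is at most $2\alpha$ and the cost is $u(C)$.

A call $C$ of rank $i+1$ divides its rounds into $T_i$ \emph{blocks} of $T_i$ consecutive rounds. We maintain the following data structures.
\begin{enumerate}
\item One {\bf coarse child}. This is a call of rank $i$ whose rounds are the first rounds of the blocks.
\item For the current block, a filter with $K=K_i$, $Q\ge4\alpha K_i$ and $R=h+G-1$.
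\item For the current block, $G$ {\bf fine children}, numbered $r=0,\dots,G-1$. These are calls of rank $i$ whose rounds are the rounds of the block.
\end{enumerate}

\paragraph{First Round of a Block.}
We discard the filter and the fine children of the previous block. We hand to the coarse child all alive jobs of $C$ that it does not have yet. Its output assigns all alive jobs of $C$, and we call this assignment the \emph{prediction} for the block. We then start a new filter and new fine children.

\paragraph{Later Rounds.}
We insert the newly handed jobs into the filter. Jobs of the prediction may also enter the filter: either they start there at their predicted positions, or they are inserted in a later round. The two constructions differ in this respect. At the end of the round, we hand to fine child $r$ every alive job of the filter with label at least $h+r$ that it does not have yet.

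\paragraph{Output.}
The pieces of an alive job $j$ are the pairs $(r,p)$ with $0\le r<G$ and $1\le p\le K_i$. We put piece $(r,p)$ on the server given by the first of the following rules that applies.
\begin{enumerate}
\item If $j$ was handed to fine child $r$, use the position of piece $p$ in that child.
\item If $j$ is in the filter, use the position of piece $p$ in the filter.
\item Otherwise, use the position of piece $p$ in the prediction.
\end{enumerate}
Under the second rule we have $\ell(j)<h+r\le R$, so the piece is placed by (F4). In the first round of a block, the output agrees with the prediction. Since labels never decrease, fine child $r$ uses only servers in $Z_{h+r}$.

\subsection{The Cost of the Template}

\begin{definition}[Short Jobs]
A job handed to $C$ is {\bf short} in a block if its lifetime lies strictly between the first and the last round of that block. For a block $b$, we write
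\begin{itemize}
\item $u_b$ for the number of jobs handed to $C$ in the later rounds of $b$,
\item $d_b$ for the number of short jobs,
\item $a_b$ for the number of active jobs in the filter at the end of $b$, and
\item $f_b$ for the number of placements made by Algorithm~\ref{alg:insert} during $b$, divided by $K_i$.
\end{itemize}
\end{definition}

Every job in the filter is alive in some round of the block. If it is not short, then it is alive in the first or in the last round. The jobs alive at one time are $\alpha$-feasible. Hence \emph{Lemma~\ref{lem:active} applies to the filter of block $b$ with $d=d_b$.}

\begin{lemma}\label{lem:cost}
Suppose that every block of every call satisfies
\begin{equation}\label{eq:block}
a_b\le u_b/\lambda+3d_b\qquad\text{and}\qquad f_b=O\big(h(u_b+\lambda d_b)\big).
\end{equation}
Then a call $C^*$ of rank $\lambda$ has $\cost(C^*)=O(\lambda^2h)\cdot u(C^*)$.
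\end{lemma}

\begin{proof}
Let $U=u(C^*)$. We give $C^*$ weight $1$. A coarse child has the weight $w(C)$ of its parent $C$, and a fine child has weight $w(C)/G$. For a call $C$ of positive rank, let $d(C)=\sum_b d_b$. In Part~1 we bound the weighted number of short jobs at each rank, in Part~2 the weighted number of all jobs, and in Part~3 the cost.

\paragraph{Part 1: Short Jobs Are Not Duplicated.}
Call a job \emph{inner} for $C$ if it is handed to $C$ and its lifetime lies strictly between the first and the last round of $C$. A job that is inner for a child is also inner for its parent.

Suppose that $j$ is inner for a fine child of block $b$. Then $j$ is alive neither in the first round of any block nor in any round of another block. So it is handed neither to the coarse child nor to the fine children of other blocks. Thus the children of $C$ for which $j$ is inner are either some fine children of one block, or just the coarse child. In both cases their total weight is at most $w(C)$. By induction, the calls of any one rank for which $j$ is inner have total weight at most $1$.

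A short job of $C$ is inner for $C$, and it is short in only one block. For every $i\ge1$, we conclude that
\begin{equation}\label{eq:short}
\sum_{C\text{ of rank }i}w(C)\,d(C)\le U .
\end{equation}

\paragraph{Part 2: The Number of Jobs Grows Additively.}
Let $U_i$ be the sum of $w(C)u(C)$ over all calls of rank $i$, so that $U_\lambda=U$. The coarse child of $C$ never receives a short job, so it receives at most $u(C)-d(C)$ jobs. Each fine child of block $b$ receives at most $a_b$ jobs. By \eqref{eq:block} and $\sum_bu_b\le u(C)$, the children of $C$ contribute at most
\[
w(C)\Big(u(C)-d(C)+\sum_ba_b\Big)\le w(C)\Big(\big(1+\tfrac1\lambda\big)u(C)+2d(C)\Big).
\]
With \eqref{eq:short}, this gives $U_i\le(1+1/\lambda)U_{i+1}+2U$. Hence $U_i\le e(2\lambda+1)U$ for all $i$.

\paragraph{Part 3: Counting Moves.}
Consider a later round of a block, and a piece $(r,p)$ of $j$ that is new or has moved. If $j$ has been handed to fine child $r$, then piece $p$ is new or has moved in that child. Otherwise, Algorithm~\ref{alg:insert} placed piece $p$ in this round. The later rounds of $b$ therefore cost at most $f_b$, plus $1/G$ times the total cost of the fine children of $b$.

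Now consider the first round of a block, and a piece $(r,p)$ of $j$ that is new or has moved. Either piece $p$ is new or has moved in the coarse child, or there is a previous block $b$ whose prediction gave it the same position. In the second case, $(r,p)$ was away from its predicted position at the end of $b$. Then Algorithm~\ref{alg:insert} placed piece $p$ during $b$, or $j$ was handed to fine child $r$. Such pieces cost at most $f_b+a_b$. Altogether,
\[
w(C)\cost(C)\le\sum_{C'\text{ child of }C}w(C')\cost(C')+w(C)\sum_b(2f_b+a_b).
\]
By \eqref{eq:block}, the last sum is $O(h(u(C)+\lambda d(C)))$. We add this inequality over all calls of positive rank, and use \eqref{eq:short} and Part~2. This gives
\[
\cost(C^*)\le U_0+\sum_{i=1}^{\lambda}O\big(h(U_i+\lambda U)\big)=O(\lambda^2hU).\qedhere
\]
\end{proof}

\section{Deterministic Algorithms with Known Load}
\label{sec:algorithms}

It remains to specify the filters, to bound the load, and to verify \eqref{eq:block}.

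\subsection{Warm-Up: Separate Capacity for Each Rank}

\begin{theorem}\label{thm:warmup}
Given $\alpha$, a deterministic online algorithm maintains an ordinary assignment with load at most $(4\lambda+5)\alpha$ and cost $O(\lambda^2h\,m)$ on $m$ updates.
\end{theorem}

We take $G=1$ and $K_i=1$, so that $R=h$. Each filter starts empty and has capacity $Q=4\alpha$. Whenever a server has reached label $h$, we insert into the filter all jobs that the prediction assigns to this server. We repeat this within the same round until no such job is left.

\paragraph{Load}
\begin{proof}
We show by induction that a call of rank $i$ has load at most $B_i=4\alpha(i+1)$. This holds for rank $0$. In a call of rank $i+1$, the filter contributes at most $4\alpha$ jobs to each server. A server outside $Z_h$ has at most $B_i$ jobs from the prediction and none from the fine child. A server in $Z_h$ has at most $B_i$ jobs from the fine child and none from the prediction. So the load is at most $B_i+4\alpha=B_{i+1}$. Lemma~\ref{lem:top} adds $\alpha$.
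\end{proof}

\paragraph{Recourse}
\begin{proof}
Consider the end of a block $b$ of a call of rank $i+1\le\lambda$. Let $z=\alpha|Z_h|$, and let $x$ be the number of jobs inserted into the filter. Then $x\le u_b+B_i|Z_h|\le u_b+4\lambda z$. The servers in $Z_1$ are full, so $\alpha|Z_1|\le x/4$. Lemma~\ref{lem:active} gives
\[
z\le\frac{u_b+4\lambda z}{8\lambda^2}+\frac{d_b}2\le\frac{u_b}{8\lambda^2}+\frac z4+\frac{d_b}2,
\qquad\text{so}\qquad z\le\frac{u_b}{6\lambda^2}+\frac{2d_b}3 .
\]
It follows that $a_b\le2z+d_b\le u_b/\lambda+3d_b$ and $x=O(u_b+\lambda d_b)$. Each insertion makes at most $h$ placements, so $f_b\le hx$. This proves \eqref{eq:block}, and Lemmas~\ref{lem:cost} and~\ref{lem:top} give the bound on the cost.
\end{proof}

\subsection{Constant Load for Split Jobs}

We now make two changes. First, the filter starts from the prediction and has only slightly more capacity than the prediction needs. Second, there are $\lambda$ fine children, so a server passes from the filter to the children in $\lambda$ small steps. By (F2), the jobs on a server lag behind the server by at most one step.

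\begin{theorem}\label{thm:split}
Given $\alpha$, a deterministic online algorithm maintains a $\lambda^{\lambda+1}$-split assignment with load at most $15\alpha$ and cost $O(\lambda^2h\,m)$ on $m$ updates.
\end{theorem}

We take $G=\lambda$ and $K_i=\lambda^{i+1}$, so that $R=h+\lambda-1$. Define integers
\[
P_0=4\alpha K_0,\qquad Q_i=P_i+\alpha K_i/\lambda,\qquad P_{i+1}=(\lambda+1)Q_i .
\]
In a call of rank $i+1$, each filter has capacity $Q_i$. It starts with all jobs of the prediction at their predicted positions. The ratios $B_i=P_i/K_i$ satisfy $B_0=4\alpha$ and $B_{i+1}=(1+1/\lambda)(B_i+\alpha/\lambda)$. For $i\le\lambda$, induction gives
\[
4\alpha\le B_i\le(1+1/\lambda)^i(4\alpha+i\alpha/\lambda)\le5e\alpha<14\alpha .
\]
In particular, $Q_i\ge4\alpha K_i$, as the template requires.

\paragraph{Load}
\begin{proof}
We show by induction that a call of rank $i$ puts at most $P_i$ pieces on each server. This holds for rank $0$. Consider a call of rank $i+1$. Its predictions have at most $P_i<Q_i$ pieces per server, so its filters start with no full server. Every alive job of the call is in the filter, so the third output rule is never used.

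Fix a server $v$, and let $\theta$ be the number of $r\in\{0,\dots,\lambda-1\}$ with $h+r\le\ell(v)$. Only these $\theta$ fine children can use $v$. They contribute at most $\theta P_i$ pieces.

Let piece $p$ of an alive job $j$ be on $v$ in the filter. The output uses this position for $(r,p)$ only if $h+r>\ell(j)$. By (F2), this requires $h+r\ge\ell(v)$, which holds for at most $\lambda-\theta+1$ values of $r$. The number of output pieces on $v$ is therefore at most
\[
\theta P_i+(\lambda-\theta+1)Q_i\le(\lambda+1)Q_i=P_{i+1}.
\]
A call of rank $\lambda$ thus has load less than $14\alpha$, and Lemma~\ref{lem:top} adds $\alpha$.
\end{proof}

\paragraph{Recourse}
\begin{proof}
Consider the end of a block $b$ of a call of rank $i+1$. Each server in $Z_1$ is full, so it has gained at least $\alpha K_i/\lambda$ pieces during the block. No server has lost pieces, and at most $K_iu_b$ pieces were added. Hence $\alpha|Z_1|\le\lambda u_b$. Lemma~\ref{lem:active} gives
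\[
\alpha|Z_h|\le\frac{u_b}{2\lambda}+\frac{d_b}2\qquad\text{and}\qquad a_b\le\frac{u_b}{\lambda}+2d_b .
\]
Inserting a piece makes at most $h$ placements if its job has label less than $h$ at that moment. Otherwise it makes at most $R$ placements, and the job is active. Therefore
\[
f_b\le hu_b+(h+\lambda)a_b=O\big(h(u_b+\lambda d_b)\big).
\]
This proves \eqref{eq:block}, and Lemmas~\ref{lem:cost} and~\ref{lem:top} give the bound on the cost.
\end{proof}

\section{Rounding: From Split Jobs to Whole Jobs}
\label{sec:rounding}

\begin{lemma}\label{lem:round}
Fix a sequence of updates with $A\ge1$ arrivals, and for each time a $K$-split assignment with load at most an integer $L$. Suppose that pieces move $MK$ times in total. A randomized online algorithm, which sees the split assignments one at a time, maintains an ordinary assignment with load at most $44L$ and expected cost $O(A+M)$.
\end{lemma}

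Let $\kappa=44L$. Every job holds a \emph{ticket} $p\in\{1,\dots,K\}$ and sits on the server of its piece $p$. After an update, we remove the departed job, if there is one, and proceed as follows. Ties are broken by a fixed order of the jobs.
\begin{enumerate}
\item Put the new job, if there is one, into a queue.
\item Go through the pieces that have moved. If such a piece is the ticket of its job, we call the move a {\bf hit}. We then remove the job from its server and add it to the queue.
\item While the queue is not empty, take its first job, {\bf draw} a new uniformly random ticket for it, and put it on the corresponding server. If this server now has $\kappa+1$ jobs, we call the draw an {\bf overflow}. We then remove all $\kappa+1$ jobs and add them to the queue.
\end{enumerate}

\begin{proof}
The load is at most $\kappa$ whenever the queue is empty. After $X$ hits and $Y$ overflows, let $W=X+(\kappa+1)Y$. At most $A+W$ draws have been made, and the cost is at most the number of draws. So it suffices to bound $W$.

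Think of the tickets as read from a table of independent uniform entries, with one entry for the $k$-th draw of each job and each $k$. Fix $w\ge1$, and stop the run directly after the hit or overflow that makes $W\ge w$. The \emph{record} of the stopped run consists of
\begin{enumerate}
\item the set of the $X$ moves that were hits,
\item the positions of the $Y$ overflows in the sequence of all draws, and
\item for each overflow, the ticket just drawn and the tickets of the other $\kappa$ jobs on the server, given as a set of pieces.
\end{enumerate}
The updates and the split assignments are fixed. The record therefore determines the contents of the queue throughout the stopped run, and so it determines which job makes each draw. It prescribes the value of one table entry for each hit, and of $\kappa+1$ entries for each overflow. These entries are distinct, because a job draws again after each such event that involves it. A given record thus occurs with probability at most $K^{-W}$.

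We count the records with given $X$ and $Y$. There are at most $(MK)^X/X!$ choices for the hits, and at most $2^{A+W}$ choices for the positions of the overflows. Given these and the earlier overflows, we know the time of the next overflow and the job that causes it. Its ticket has $K$ possible values and determines the server. The other $\kappa$ tickets are among the at most $LK$ pieces on that server. This leaves at most $K(LK)^\kappa/\kappa!$ choices per overflow.

Let $q=L^\kappa/\kappa!\le(eL/\kappa)^\kappa\le16^{-\kappa}$. The powers of $K$ cancel. Using $2^W\le4^W2^{-w}$ for $W\ge w$, the probability that $W$ ever reaches $w$ is at most
\[
\sum_{X,Y:\,W\ge w}\frac{M^X}{X!}\,2^{A+W}q^Y
\;\le\;2^{A-w}\sum_{X\ge0}\frac{(4M)^X}{X!}\sum_{Y\ge0}\big(4^{\kappa+1}q\big)^Y
\;\le\;2^{A+6M+1-w}.
\]
The last step uses $e^4<2^6$ and $4^{\kappa+1}q\le1/2$. Hence the algorithm terminates with probability $1$, and the expected final value of $W$ is $O(A+M)$.
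\end{proof}

The algorithm of Theorem~\ref{thm:split} is deterministic. If the updates are fixed in advance, then so are its split assignments, and Lemma~\ref{lem:round} applies with $L=15\alpha$.

\begin{theorem}\label{thm:rounded}
Given $\alpha$, a randomized online algorithm maintains an ordinary assignment with load at most $660\alpha$. Its expected cost on any fixed sequence of $m$ updates is $O(\lambda^2h\,m)$.
\end{theorem}

\section{Generalization to Unknown and Changing Load}
\label{sec:agnostic}

We now drop the bound $\alpha$ and compete with $\OPT_t$ at every time $t$.

\begin{lemma}\label{lem:layers}
A deterministic online algorithm partitions the alive jobs into layers $0,1,2,\dots$ with the following properties.
\begin{enumerate}
\item Layer $k$ is $2^k$-feasible at all times.
\item After update $t$ is processed, every nonempty layer $k$ has $2^k<8\,\OPT_t$.
\item During $m$ updates, jobs change layers at most $m/3$ times.
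\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{file} a job, put it into the lowest layer $k$ that stays $2^k$-feasible with it. Layer $\lceil\log\OPT_t\rceil$ accepts every alive job, so the chosen layer has $2^k<2\,\OPT_t$. We file each job when it arrives and remove it when it departs. After each update, as long as some nonempty layer $k$ has $2^k\ge8\,\OPT_t$, we \emph{flush} the highest such layer: we empty it and file its jobs again. The first two properties are immediate.

For the third, consider a flush of layer $k$ at time $t$, and let $j_1,\dots,j_s$ be the jobs in it. Note that $k\ge3$. When $j_i$ was filed in layer $k$, it was refused by layer $k-1$. By Hall's theorem, there is a set $Y_i\supseteq S_{j_i}$ such that, at that moment, $2^{k-1}|Y_i|$ jobs of layer $k-1$ were confined to $Y_i$. Call these jobs \emph{witnesses}, and let $Y=\bigcup_iY_i$.

There are at least $2^{k-1}|Y|$ distinct witnesses. To see this, let $Y'=Y_1\cup\dots\cup Y_{i-1}$. Layer $k-1$ is always $2^{k-1}$-feasible, so at most $2^{k-1}|Y_i\cap Y'|$ of the witnesses for $j_i$ are confined to $Y'$. At least $2^{k-1}|Y_i\setminus Y'|$ are not, and these differ from all witnesses for $j_1,\dots,j_{i-1}$.

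At time $t$, at most $\OPT_t|Y|\le2^{k-3}|Y|$ alive jobs are confined to $Y$. Hence $s\le2^{k-3}|Y|$, and at least $3\cdot2^{k-3}|Y|\ge3s$ witnesses have departed. Layer $k-1$ is never flushed while layer $k$ is nonempty. So each of these witnesses departed from layer $k-1$, and it did so after the previous flush of layer $k$, if there was one. We charge the flush to these departures. No departure is charged twice, which proves the third property.
\end{proof}

\begin{theorem}\label{thm:main}
Dynamic load balancing on $n$ servers admits the following online algorithms, with $\lambda=\max\{2,\lceil\log\log n\rceil\}$.
\begin{enumerate}
\item A randomized algorithm with load $O(\OPT_t)$ at every time $t$, whose expected cost on any fixed sequence of $m$ updates is $O(m\lambda^2\log\lambda)$.
\item A deterministic algorithm with load $O(\lambda\cdot\OPT_t)$ at every time $t$ and cost $O(m\lambda^2\log\lambda)$.
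\item A deterministic algorithm for split assignments with load $O(\OPT_t)$ at every time $t$ and cost $O(m\lambda^2\log\lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Maintain the layers of Lemma~\ref{lem:layers}. On layer $k$, run the algorithm of Theorem~\ref{thm:rounded}, \ref{thm:warmup} or~\ref{thm:split}, respectively, with $\alpha=2^k$. A job that changes layers departs from one instance and arrives as a new job in another.

The instances receive $O(m)$ updates in total, and these depend only on the original updates. Since $h=O(\log\lambda)$, the bounds on the cost follow. The values $2^k$ of the nonempty layers sum to less than $16\,\OPT_t$, which gives the bounds on the load.
\end{proof}

\end{document}
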